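\documentclass[11pt, a4paper, oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb, mathtools}
\usepackage[margin=2.8cm]{geometry}
\usepackage[hidelinks]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\IET}{\mathrm{IET}}
\DeclareMathOperator{\av}{av}
\DeclareMathOperator{\dev}{dev}
\DeclareMathOperator{\Cov}{Cov}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\title[A diophantine threshold for amenability]{Amenability of groups of
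interval exchanges has a sharp diophantine threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the group of interval exchange transformations whose angles are
integer combinations of $\theta_1,\dotsc,\theta_d$ is amenable if the exponent
of simultaneous approximation of $\theta$ is larger than $1/2$, and contains an
infinite subset with relative property~(T) if this exponent is smaller than
$1/2$. The threshold does not depend on $d$.
\end{abstract}

\maketitle

\section{Introduction}

Two questions have guided the study of the group $\IET$ of interval exchange
transformations: Katok's question about free subgroups, and the question of
amenability (see~\cite{cornulier_bourbaki} and~\cite[Question~1.6]{JMMS}). For
the first one, topological genericity and measure genericity lead to the same
answer. A generic pair satisfies a relation, in the former sense by Dahmani,
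Fujiwara and Guirardel~\cite{DFG} (under an admissibility assumption), and in
the latter sense by Gou\"ezel~\cite{gouezel}.

Work on the second question is organized by the rank of the group of angles.
Following Juschenko and Monod~\cite{JM}, Juschenko, Matte Bon, Monod and de la
Salle~\cite[Theorem~1.9]{JMMS} proved amenability in rank at most $2$, using
the recurrence of the random walk on $\Z^2$. From rank $3$ on, they found
nontrivial Poisson boundaries, and Garban~\cite{garban} showed that a
strengthening of their criterion fails on every transient graph. This suggests
that the rank is what decides amenability. We prove that it is not. The
deciding quantity is a diophantine exponent, and in every rank $d\geq3$ the two
notions of genericity lead to opposite answers.

Let us fix some notation. We view interval exchanges as right-continuous
bijections $g$ of $\T=\R/\Z$ with finitely many \emph{angles} $g(t)-t$. For
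$\theta\in\R^d$, let $\IET(\theta)$ be the group of those whose angles lie in
the subgroup of $\T$ generated by $\theta_1,\dotsc,\theta_d$. Their
discontinuities are arbitrary, so that every finitely generated subgroup of
$\IET$ is contained in some $\IET(\theta)$. All groups are discrete. Write
$\|t\|$ for the distance from $t$ to $\Z$, and set
\[
  \omega(\theta)=\sup\bigl\{a : \max\nolimits_i\|q\theta_i\|\leq q^{-a}
  \text{ for infinitely many integers } q\geq1\bigr\}.
\]

A subset $Y$ of a group $G$ has \emph{relative
property~(T)}~\cite{cornulier_relative} if, for every $\alpha>0$, there are a
finite set $F\subseteq G$ and $\epsilon>0$ such that, in any unitary
representation of $G$, a unit vector moved at most $\epsilon$ by the elements
of $F$ is moved at most $\alpha$ by the elements of $Y$. This passes to any
group containing $G$. If $Y$ is infinite, it prevents $G$ from having the
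Haagerup property, and a fortiori from being amenable.

\begin{thm}
\label{main_thm} Let $d\geq1$ and $\theta\in\R^d$.
\begin{enumerate}
\item If $\omega(\theta)>1/2$, or more generally if $\liminf_{q\to\infty}
\sqrt q\,\max_i\|q\theta_i\|=0$, then $\IET(\theta)$ is amenable.
\item If $\omega(\theta)<1/2$, then $\IET(\theta)$ contains an infinite subset
with relative property~(T).
\end{enumerate}
\end{thm}

\begin{cor}
\label{cor:generic} Let $d\geq 3$.
\begin{enumerate}
\item The set of $\theta\in\R^d$ for which $\IET(\theta)$ is amenable contains
a dense $G_\delta$ set, and has Hausdorff dimension $2(d+1)/3<d$. The same
holds for the Haagerup property.
\item If the $\theta_i$ are algebraic, then $\IET(\theta)$ is amenable if and
only if they generate a subgroup of $\T$ of rank at most $2$.
\item Fix finitely many permutations. For a dense $G_\delta$ set of length
parameters, the corresponding interval exchanges generate an amenable group.
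\end{enumerate}
\end{cor}
\begin{proof}
The set $\{\omega=\infty\}$ is a dense $G_\delta$ set, and $\{\omega\geq a\}$
has dimension $(d+1)/(1+a)$ for $a\geq1/d$ by Jarn\'ik~\cite{jarnik}. This
gives (1), and also (3) since angles are integer combinations of lengths. If
$1$ and three of the $\theta_i$ are algebraic and rationally independent, then
$\omega(\theta)\leq1/3$ by Schmidt~\cite{schmidt}. Together
with~\cite[Theorem~1.9]{JMMS}, this gives (2).
\end{proof}

\begin{rmk}
By Dirichlet's theorem, $\omega\geq1/2$ in rank at most $2$, with equality for
typical parameters of rank $2$. The theorem of~\cite{JMMS} thus reaches the
critical exponent. We do not decide the remaining critical cases, in which the
rank is at least $3$, $\omega(\theta)=1/2$, and the lower limit in
Theorem~\ref{main_thm} is positive.

The second half of Theorem~\ref{main_thm} implies that $\IET$ itself is not
amenable. The subset it provides consists of involutions exchanging two short
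intervals. In contrast, no infinite subgroup of $\IET$ has
property~(T)~\cite{DFG}.
\end{rmk}

Both halves of the proof rest on square root cancellation, which is why they
meet at the same exponent.

For the first half we start, as in~\cite{DFG}, from nearby rational
parameters, with denominator $q$. Place $q$ marks on the circle, close to the
multiples of $1/q$. A generator permutes the marks and displaces each of them
by about $\eta/q$, where $\eta=\max_i\|q\theta_i\|$. To hide these $q$
displacements, it suffices to perturb the marks independently by a large
multiple of $\sqrt q\cdot\eta/q$. There is room to do so when $\sqrt q\,\eta$
is small. What happens between the marks is described by a group of smaller
rank, and we conclude by induction.

For the second half, an almost invariant vector yields a random subset of
$\Z^d$ whose law is almost invariant under finitely many interval exchanges.
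We must show that its density does not vary, even very slowly, from one scale
to another. We prove that any variation creates a correlation between what one
sees just to the left and just to the right of a point of the circle. As the
scale decreases, such a correlation either survives or is replaced by another
one. It therefore reaches a bounded scale, where it is incompatible with almost
invariance, because an interval exchange can cut the circle and glue it back
differently. To gain a factor $A$ in precision, we average about $A^2$
neighboring observations. Dividing the scale by $A$ makes room for $A^\beta$ of
them, for any $\beta<1/\omega(\theta)$.

Almost invariant random sets are central in~\cite{JM,JMMS}, where they are
finite. We also borrow three general tools: the use of spectral measures for
relative property~(T), as in~\cite{burger,shalom}; the finitary form of the
mean ergodic theorem, as in~\cite{tao}; and the exponential mechanism of
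McSherry and Talwar~\cite{MT}, used to keep adaptive choices stable as
in~\cite{dwork}. We prove what we need of them.

\medskip

Section~\ref{sec:amenable} proves the first half of Theorem~\ref{main_thm}.
Section~\ref{sec:dioph} reduces the second half to a statement on random sets,
Theorem~\ref{thm:random}. Section~\ref{sec:scale} contains the change of scale,
and Section~\ref{sec:end} completes the proof.

\section{The well approximable case}
\label{sec:amenable}

It is convenient to express the hypotheses in terms of subgroups of $\R$.

\begin{definition}
Let $a>0$. A subgroup $L$ of $\R$ is $a$-approximable if there are real numbers
$T_n\to\infty$ such that $T_n^a\|T_n\lambda\|\to0$ for all $\lambda\in L$.
\end{definition}

This property passes to subgroups and to dilates of $L$. If $1\in L$, one may
replace $T_n$ by the nearest integer $q_n$, since $\|q_n\lambda\|\leq
\|T_n\lambda\|+|\lambda|\,\|T_n\|$. Hence $L_\theta=\Z+\sum_i\Z\theta_i$ is
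$a$-approximable if and only if $\liminf q^a\max_i\|q\theta_i\|=0$. In
particular, $\omega(\theta)$ only depends on $L_\theta$ up to dilation.

Let $G(L)$ be the group of bijections of $\R$ which translate finitely many
bounded intervals $[a,b)$ by elements of $L$ and fix all other points. Dilating
$L$ does not change the isomorphism class of $G(L)$, and $\IET(\theta)$ embeds
in $G(L_\theta)$. The first half of Theorem~\ref{main_thm} is therefore a
consequence of the following statement.

\begin{thm}
\label{thm:amenable} If $L$ is finitely generated and $1/2$-approximable, then
$G(L)$ is amenable.
\end{thm}

We argue by induction on the rank of $L$. If it is at most $1$, then $G(L)$ is
locally finite. Assume it is at least $2$, and fix a finite set $S\subseteq
G(L)$ and $\alpha\in(0,1)$. We will construct a probability measure which is
$C\alpha$-invariant under $S$ in total variation, for an absolute constant $C$.

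After an affine change of coordinate, $1\in L$ and $S$ is supported in $[0,1)$,
which we identify with $\T$. Let $\Sigma\subseteq\T$ consist of $0$ and the
discontinuities of the elements of $S$, and let $m=\#\Sigma$. On each arc cut
out by $\Sigma$, an element of $S$ is a translation by one of finitely many
numbers $\lambda_1,\dotsc,\lambda_k\in L$.

Let $q$ be a large term of a sequence of integers given by the hypothesis. Let
$\chi:L\to\Z$ be the homomorphism sending each element $e$ of a fixed basis to
the integer nearest to $qe$, and put $\varrho(\lambda)=\lambda-\chi(\lambda)/q$.
For large $q$ we have $\chi(1)=q$, and
\begin{equation}
\label{eq:small_rho}
  \varrho_j\coloneqq\varrho(\lambda_j)=o(q^{-3/2}).
\end{equation}
The group $L'=\varrho(L)$ is nonzero, it has smaller rank than $L$ since
$\varrho(1)=0$, and $qL'\subseteq L$. By induction, $G(L')$ is amenable.

Let $w=1/(2mq)$. Moving the origin of $\T$, we may assume that all points $i/q$
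are at distance at least $w$ from $\Sigma$. As $q$ is large, each arc cut out
by $\Sigma$ contains such a point.

A \emph{marking} is a family $u=(u_i)_{i\in\Z/q\Z}$ of elements of $L'$ with
$|u_i|<w$. Its \emph{marks} $i/q+u_i$ cut the circle into the arcs
$J_i(u)=[i/q+u_i,(i+1)/q+u_{i+1})$. For $t\in J_i(u)$, let $\zeta_u(t)$ be the
representative of $t-i/q$ in $[u_i,1/q+u_{i+1})$. An interval exchange $h$ is
\emph{$(u,u')$-adapted} if
\[
  \zeta_{u'}(h(t))-\zeta_u(t)\in L'\qquad\text{for all }t\in\T.
\]
Adapted maps can be composed and inverted in the obvious way. Let $N$ be the
group of $(0,0)$-adapted maps.

\begin{lem}
\label{lem:adapted} The group $N$ is amenable. For every marking $u$, there is
a $(0,u)$-adapted map $h_u$.
\end{lem}
\begin{proof}
Choose $a\in L'$ with $a\geq1/q$. Sending $t\in J_i(0)$ to $ia+\zeta_0(t)$, for
$0\leq i<q$, conjugates $N$ to a subgroup of $G(L')$.

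For the second claim, it suffices to find a $(u,u')$-adapted map when $u$ and
$u'$ differ at a single index $i$, say with $\ell=u'_i-u_i>0$. The functions
$\zeta_u$ and $\zeta_{u'}$ agree outside the arc $I=[i/q+u_i,i/q+u'_i)$, and
$\zeta_{u'}=\zeta_u+1/q$ on $I$. Let $h$ be the identity outside $I$, and the
rotation by $-1/q$ on $I$, seen as a circle of length $\ell$. Then
$\zeta_{u'}\circ h-\zeta_u$ takes its values in $\ell\Z\subseteq L'$.
\end{proof}

Let $s\in S$. Near $i/q$, it is the translation by some $\lambda_{j(i)}$. It
maps the arc of radius $w$ around $i/q$ to the arc of radius $w$ around
$\pi(i)/q+\varrho_{j(i)}$, where $\pi(i)=i+\chi(\lambda_{j(i)})$. These images
are disjoint and $|\varrho_{j(i)}|<w$, so $\pi$ is a permutation of $\Z/q\Z$.
For a marking $u$, define $su$ by $(su)_{\pi(i)}=u_i+\varrho_{j(i)}$.

\begin{lem}
\label{lem:gen_adapted} If $u$ and $su$ are markings, then $s$ is
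$(u,su)$-adapted.
\end{lem}
\begin{proof}
The map $s$ sends the marks of $u$ bijectively to the marks of $su$. Consider
an arc cut out by $\Sigma$, on which $s$ is the translation by $\lambda_j$.
There, $\zeta_u$ and $\zeta_{su}\circ s$ have slope $1$, and they jump by
$-1/q$ at the same points. Their difference is thus constant. The arc contains
a mark, at which the difference equals $\varrho_j\in L'$.
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{thm:amenable}]
For $x=(x_{ij})\in(\Z^k)^{\Z/q\Z}$, put $u(x)_i=\sum_jx_{ij}\varrho_j$. Define
$sx$ by adding $1$ to each coordinate $x_{i,j(i)}$ and then permuting the
indices $i$ by $\pi$, so that $u(sx)=su(x)$.

Let $M=\lceil\sqrt q/\alpha\rceil$, and let $\psi$ be the unit vector of
$\ell^2(\Z)$ proportional to $n\mapsto(M-|n|)_+$. Then
$\langle\psi,\psi(\cdot+1)\rangle\geq1-C/M^2$. Take $x$ random, with
independent coordinates of law $\psi^2$. This law is invariant under
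permutations of the indices, and $s$ shifts $q$ coordinates by $1$. The square
roots of the laws of $x$ and $sx$ thus have scalar product at least $1-Cq/M^2$,
and these laws are at total variation distance at most $C\alpha$.

By~\eqref{eq:small_rho}, $k(M+1)\max_j|\varrho_j|<w$ if $q$ is large. Then
$u(x)$ and $u(sx)$ are always markings, and Lemma~\ref{lem:gen_adapted} gives
\[
  s\,h_{u(x)}=h_{u(sx)}\,c(s,x),\qquad c(s,x)\in N.
\]
Only finitely many elements $c(s,x)$ occur. By Lemma~\ref{lem:adapted}, there
is a random $n\in N$, independent of $x$, whose law is $\alpha$-invariant under
left multiplication by each of them. The law of $s\,h_{u(x)}n$ is then within
$\alpha$ of that of $h_{u(sx)}n$, which is within $C\alpha$ of that of
$h_{u(x)}n$.

The group generated by $S$ acts freely on $\IET$ by left multiplication, and we
have found almost invariant probability measures for this action. It is
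therefore amenable, by Reiter's criterion.
\end{proof}

\section{The diophantine case}
\label{sec:dioph}

From now on $\omega(\theta)<1/2$. By Dirichlet's theorem, $L_\theta$ has rank
at least $4$. Choose a primitive element $a$ of $L_\theta$ in $(0,1/2)$. The
group $a^{-1}L_\theta$ has a basis of the form $(1,\theta')$, and
$\omega(\theta')=\omega(\theta)$. Dilation by $a$ embeds in $\IET(\theta)$ the
group of exchanges of $[0,2)$ with translations in $L_{\theta'}$. Replacing
$\theta$ by $\theta'$, we may thus work on $[0,2)\simeq\T\times\Z/2\Z$, and
assume that $1,\theta_1,\dotsc,\theta_d$ are rationally independent, with
$d\geq3$.

For $x\in\Z^d$, write $\theta(x)=\sum x_i\theta_i\in\T$ and $|x|=\max|x_i|$.
Let $\Gamma$ be the group of interval exchanges of $\T$ whose angles and
discontinuities belong to $\theta(\Z^d)$. Through $\theta$, it acts on $\Z^d$,
and hence on $\Omega=\{0,1\}^{\Z^d}$ by $(gB)(gx)=B(x)$. Let $Q_R=\{x:|x|\leq
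R\}$, and let $X_R$ be uniformly distributed in $Q_R$. The letter $C$ denotes
constants depending only on $\theta$ and on the exponents fixed below. We will
often use that, for a bounded function $\Phi$ on $\Z^d$,
\begin{equation}
\label{eq:shift}
  |\E\,\Phi(X_R+y)-\E\,\Phi(X_R)|\leq C\,\frac{|y|}{R}\,\sup|\Phi|.
\end{equation}

The diophantine hypothesis enters only through the following transference
lemma.

\begin{lem}
\label{lem:dense} There is $\gamma\in(2,3)$ such that, for large $r$, the set
$\theta(Q_r)$ meets every arc of length $r^{-\gamma}$. Moreover, if $I$ is an
arc of length at most $1/r$, then $\P(\theta(X_r)\in I)\leq Cr^{-1/2}$.
\end{lem}
\begin{proof}
Choose $a\in(\omega(\theta),1/2)$ and $2<\gamma<\gamma'<3$ with $a\gamma'<1$.
Then $\max_i\|k\theta_i\|\geq |k|^{-a}/C$ for all integers $k\ne0$. Given an
arc of length $r^{-\gamma}$, take a smooth probability density $\psi$ supported
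in it, with $|\hat\psi(k)|\leq C_m(1+|k|r^{-\gamma})^{-m}$ for all $m$. Let $Y$
be the sum of $m$ independent copies of $X_{r/m}$. Summing geometric series
gives $|\E\,e^{2i\pi k\theta(Y)}|\leq C_m(|k|^a/r)^m$. Splitting the Fourier
series of $\psi$ at $|k|=r^{\gamma'}$, we obtain
\[
  |\E\,\psi(\theta(Y))-1|\leq
  C_m r^{\gamma'}\bigl(r^{-(1-a\gamma')m}+r^{-(\gamma'-\gamma)m}\bigr).
\]
This tends to $0$ if $m$ is large enough, which proves the first claim.

By this claim, there are $\lfloor\sqrt r\rfloor$ vectors $y\in Q_{\sqrt r}$ for
which the arcs $I+\theta(y)$ are disjoint. By~\eqref{eq:shift}, each of them
has probability at least $\P(\theta(X_r)\in I)-Cr^{-1/2}$. The second claim
follows.
\end{proof}

We fix $\beta\in(2,\gamma)$ and $\mu\in(0,1/2)$ with $\beta/\gamma<1-\mu$.

\begin{definition}
An observable is a map $u$ from $\Omega$ to a real Hilbert space which depends
only on the coordinates in a finite set $E\subseteq\Z^d$. It is $\delta$-local
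if one can take $\theta(E)\subseteq[-\delta,\delta]$. It is a left, resp.\
right, $\delta$-local observable if one can take
$\theta(E)\subseteq[-\delta,0)$, resp.\ $\theta(E)\subseteq[0,\delta]$. We
write
\[
  u_B(x)=u(B(x+\cdot)),\qquad \av_R(u,B)=\E\,u_B(X_R).
\]
\end{definition}

A random $B\in\Omega$ is \emph{$(F,\epsilon)$-invariant} if, for all $g\in F$,
the probabilities of any event for $B$ and for $gB$ differ by at most
$\epsilon$. In the next theorem, the point is that $F$ and $\epsilon$ do not
depend on $R$.

\begin{thm}
\label{thm:random} For every $\alpha>0$, there are a finite set
$F\subseteq\Gamma$ and $\epsilon>0$ with the following property. If $B$ is
$(F,\epsilon)$-invariant, $R\geq1$, and $u:\Omega\to[0,1]$ is an
$R^{-\beta}$-local observable, then
\[
  |\E\av_R(u,B)-\E\,u(B)|\leq\alpha.
\]
\end{thm}

\begin{proof}[Proof of the second half of Theorem~\ref{main_thm}, assuming
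Theorem~\ref{thm:random}]
Let $\mathcal C$ be the group of right-continuous step functions $\T\to\Z/2\Z$
with jumps in $\theta(\Z^d)$. The group $\mathcal C\rtimes\Gamma$ acts
faithfully on $\T\times\Z/2\Z$ by interval exchanges, so it embeds in the group
under study. Let $f_x\in\mathcal C$ be the indicator of the arc
$[0,\theta(x))$, with $f_0=0$, and let
\[
  \mathcal X=\{x\ne0:\|\theta(x)\|\leq|x|^{-3}\}.
\]
This set is infinite by the pigeonhole principle, as $d\geq3$. We show that
$\{f_x:x\in\mathcal X\}$ has relative property~(T) in $\mathcal
C\rtimes\Gamma$.

Fix $\alpha>0$, and take $F$ and $\epsilon$ from Theorem~\ref{thm:random}. Let
$\xi$ be a unit vector in a unitary representation of $\mathcal
C\rtimes\Gamma$. Let $\chi$ be a random character of $\mathcal C$, distributed
according to the spectral measure of $\xi$. Then
$|f\xi-\xi|^2=4\P(\chi(f)=-1)$ for $f\in\mathcal C$. For $g\in\Gamma$, the
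character $g\chi:f\mapsto\chi(f\circ g)$ is distributed according to the
spectral measure of $g\xi$. Its law is thus within $2|g\xi-\xi|$ of the law of
$\chi$. Let $B=B(\chi)$ be the indicator of $\{x:\chi(f_x)=-1\}$.

Let $\mathcal C_g$ be the finite group of step functions which can only jump at
$0$, at $g^{-1}(0)$ and at the discontinuities of $g$. Comparing jumps, we see
that $f_{gx}\circ g-f_x\in\mathcal C_g$ for every $x$. Hence
$B(g\chi)=gB(\chi)$ whenever $\chi$ is trivial on $\mathcal C_g$. It follows
that $B$ is $(F,\epsilon)$-invariant as soon as $\xi$ is moved sufficiently
little by the finite set $F\cup\bigcup_{g\in F}\mathcal C_g$.

Let $x\in\mathcal X$ and $R=|x|^{3/\beta}$. The observables $B\mapsto B(0)$ and
$B\mapsto B(x)$ are $R^{-\beta}$-local. By~\eqref{eq:shift}, their averages
over $Q_R$ differ by at most $C|x|^{1-3/\beta}$. Since $B(0)=0$,
Theorem~\ref{thm:random} gives
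\[
  |f_x\xi-\xi|^2=4\,\E\,B(x)\leq8\alpha+C|x|^{1-3/\beta}.
\]
As $\beta<3$, this is at most $9\alpha$ for all but finitely many $x\in\mathcal
X$. We add the exceptional $f_x$ to the finite set.
\end{proof}

\section{Changing the scale}
\label{sec:scale}

This section is deterministic: the configuration $B$ is fixed, and only the
point of $\Z^d$ is random. Let $\kappa=1/100$.

\begin{definition}
A test of level $R$ is a tuple $\tau=(b,s^-,s^+,p^-,p^+)$ of $R^{-\beta}$-local
observables, where $s^-,p^-$ are left observables and $s^+,p^+$ are right
observables, such that:
\begin{enumerate}
\item $b$ takes values in $[0,\kappa/2]$, and $s^-,s^+$ take values in the ball
of radius $\kappa/2$ of a common Hilbert space;
\item the values of $p^-,p^+$ are zero or unit vectors of a common Hilbert
space, and every value of $p^-$ has nonnegative scalar product with every value
of $p^+$;
\item $s^\pm=0$ wherever $p^\pm\ne0$, and $b=0$ wherever $p^-\ne0$.
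\end{enumerate}
\end{definition}

The component $b$ will carry what remains of the initial observable. The pair
$p^\pm$ records almost perfect agreements between the two sides of a point, and
$s^\pm$ records a weaker correlation. To a test we associate the observables
\[
  f=b+\langle s^-,s^+\rangle+\langle p^-,p^+\rangle-(1-\kappa)|p^-|,
  \qquad m=(f,s^-,s^+,p^+).
\]
Then $|m|\leq2$. Distinguishing whether $p^-$ and $p^+$ vanish, one checks that
\begin{equation}
\label{eq:pointwise}
  f+\tfrac\kappa2(|s^-|+|s^+|)\leq\kappa.
\end{equation}
Write $\av_R(m,B)=(\bar f,\bar s^-,\bar s^+,\bar p^+)$. The \emph{score} of
$\tau$ is
\[
  S_R(\tau,B)=\bar f-\langle\bar s^-,\bar s^+\rangle-e,\qquad
  e=\max_v\bigl(\langle v,\bar p^+\rangle-1+\kappa\bigr)_+,
\]
where $v$ ranges over all values of $p^-$ on $\Omega$. It is a Lipschitz
function of $\av_R(m,B)$, with an absolute constant. Put $\xi^\pm=s^\pm\oplus
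p^\pm$, so that $|\xi^\pm|\leq1$, and let
\[
  \Cov_R(\tau,B)=\av_R(\langle\xi^-,\xi^+\rangle,B)
  -\langle\av_R(\xi^-,B),\av_R(\xi^+,B)\rangle.
\]
We have $\langle p^-,\bar p^+\rangle\leq(1-\kappa)|p^-|+e$ everywhere.
Averaging this inequality gives
\begin{equation}
\label{eq:score_cov}
  S_R(\tau,B)\leq\av_R(b,B)+\Cov_R(\tau,B).
\end{equation}

\begin{prop}
\label{prop:step} There is $c_1\in(0,\kappa/2)$ such that the following holds
for all large $R$, with $\rho=R^{1-\mu}$. To each test $\tau$ of level $R$ one
can associate a list $\mathcal L(\tau)$ of at most $R^C$ tests $\tau'$ of level
$\rho$, all satisfying $b'\leq b$, such that for every $B\in\Omega$
\[
  \max_{\tau'\in\mathcal L(\tau)}S_\rho(\tau',B)\geq
  \min(S_R(\tau,B),c_1)-C(\log R)^{-1/12}.
\]
\end{prop}

The list does not depend on $B$, and the error is summable along the sequence
of scales $R^{(1-\mu)^i}$. Both facts will be essential.

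For a Hilbert space $H$ and $h>0$, the Gaussian kernel is positive definite, so
there is a map $\phi_h$ from $H$ to the unit sphere of another Hilbert space
with
\[
  \langle\phi_h(w),\phi_h(w')\rangle=\exp(-|w-w'|^2/h^2).
\]

\begin{lem}
\label{lem:separate} Let $w,w'\in H$ be at distance $\Delta>0$. Let $W,W'$ be
random vectors such that $|W-w|\leq\Delta/100$ and $|W'-w'|\leq\Delta/100$ each
hold with probability at least $9/10$. If $\Delta/4\leq h\leq\Delta/2$, then
$|\E\,\phi_h(W)-\E\,\phi_h(W')|\geq1/2$.
\end{lem}
\begin{proof}
The scalar product with $\phi_h(w)$ is at least $0.9\,e^{-1/625}$ for
$\E\,\phi_h(W)$, and at most $0.1+e^{-3}$ for $\E\,\phi_h(W')$.
\end{proof}

The rest of the section proves Proposition~\ref{prop:step}. We drop $B$ from
the notation and regard observables as functions on $\Z^d$. Set
\[
  X=X_\rho,\quad\delta=R^{-\beta},\quad r=R^{\beta/\gamma},\quad
  n=\lfloor\sqrt{\log R}\rfloor,\quad\eta=(\log R)^{-1/12}.
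\]
By Lemma~\ref{lem:dense}, any vector of $\Z^d$ can be modified by at most $r$
so that its image under $\theta$ falls in a prescribed arc of length $\delta$.
As $r/\rho$ is a negative power of $R$, translating $X$ by $O(2^nr)$ changes
expectations by $O(R^{-c})$ for some $c>0$. We call such errors negligible.

\medskip

\emph{Step 1: smoothing.} For each $y\in Q_R$, choose $y^*$ with $|y^*-y|\leq
r$ and $\|\theta(y^*)\|\leq\delta$. Let $Z=(X_R)^*$, independent of $X$.
Applying~\eqref{eq:shift} first to $X$ and then to $X_R$, we see that $\E\,
m(X+Z)$ equals $\bar m\coloneqq\E\,m(X_R)$ up to a negligible error.

Choose $v\in Q_r$ with $\theta(v)\in[3\delta,4\delta]$. For
$N\in\{2,4,\dotsc,2^n\}$, put
\[
  W^\pm(x)=\frac1N\sum_{i=1}^Nm(x\pm iv),\qquad
  V^\pm(x)=\bigl(W^\pm(x),(W^\pm(x+z))_z\bigr),
\]
where $z$ ranges over the values of $Z$. Thus $V^\pm$ takes values in the
Hilbert space $\mathcal H$ of families $w=(w^\circ,(w^z)_z)$, with
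$|w|^2=|w^\circ|^2+\E|w^Z|^2$. The observable $V^-$ is a left one, $V^+$ is a
right one, both are $6N\delta$-local, and $V^-(x)=V^+(x-(N+1)v)$.

We claim that $N$ can be chosen so that
\begin{equation}
\label{eq:stable}
  \E|V^+(X+iv)-V^+(X)|\leq C\eta^3\qquad\text{for all }|i|\leq2N.
\end{equation}
Consider the function $x\mapsto(m(x),(m(x+z))_z)$, restricted to $Q_\rho$ and
divided by $(\#Q_\rho)^{1/2}$, as an element of $\ell^2(\Z^d;\mathcal H)$. Let
$\sigma$ be its spectral measure for the translation by $v$, of mass at most
$8$. Up to a negligible boundary term, $\E|V^+(X+iv)-V^+(X)|^2$ is at most
\[
  C\int_\T\min\Bigl(N\|t\|,\frac1{N\|t\|}\Bigr)^2\,d\sigma(t).
\]
The sum of the integrands over all powers of two $N$ is bounded. So one of our
$n$ values of $N$ makes the integral $O(1/n)=O(\eta^6)$, which proves the
claim.

Let $\dev(w)=|w^\circ-\E\,w^Z|$, a $2$-Lipschitz function on $\mathcal H$.
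Among the thresholds $t=\eta+j\eta^2$, with $j$ an integer in $[0,1/\eta)$,
choose one for which $\P(|\dev V^+(X)-t|\leq\eta^2)\leq C\eta$. Let $a^\pm(x)$
be the indicator of $\dev V^\pm(x)>t$. By~\eqref{eq:stable} and Markov's
inequality,
\begin{equation}
\label{eq:flags}
  \P\bigl(a^+(X+iv)\ne a^+(X)\bigr)\leq C\eta\qquad\text{for all }|i|\leq2N.
\end{equation}
In particular, $\P(a^-(X)\ne a^+(X))\leq C\eta$.

\medskip

\emph{Step 2: overwriting the test.} With $\phi=\phi_{\eta^2}$, define $\tau'$
by
\begin{equation}
\label{eq:overwrite}
  b'=(1-a^-)b,\qquad s'^\pm=(1-a^\pm)s^\pm,\qquad
  p'^\pm=(1-a^\pm)p^\pm\oplus a^\pm\phi(V^\pm).
\end{equation}
This is a test of level $\rho$, because $6\cdot2^n\delta\leq\rho^{-\beta}$ for
large $R$. Assume in this step that
\begin{equation}
\label{eq:spread}
  \E\bigl[a^+(X)\langle\phi(V^+(X)),\phi(w)\rangle\bigr]\leq1-\kappa
  \qquad\text{for all }w\in\mathcal H.
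\end{equation}
We show that $S_\rho(\tau',B)\geq S_R(\tau,B)-C\eta$.

Write $a=a^+(X)$ and $\bar a=\E\,a$. We translate $X$ by $iv$, average over
$1\leq i\leq N$ and use~\eqref{eq:flags}. Then we use that $\dev
V^+(X)\leq2\eta$ when $a=0$. This gives
\begin{align*}
  \E[(1-a)m(X)]&=\E[(1-a)W^+(X)]+O(\eta)\\
  &=\E[(1-a)W^+(X+Z)]+O(\eta)=\bar m-\bar a\,\tilde m+O(\eta),
\end{align*}
where $\tilde m=(\tilde f,\tilde s^-,\tilde s^+,\tilde p^+)$ is a convex
combination of values of $m$. By convexity, $\tilde m$
satisfies~\eqref{eq:pointwise}.

Where $a^-=a^+=0$, we have $f'=f$. Where $a^-=a^+=1$, we have
$f'\geq\kappa-|V^--V^+|/\eta^2$. Hence, by~\eqref{eq:stable}
and~\eqref{eq:flags},
\[
  \E\,f'(X)\geq\bar f+\bar a(\kappa-\tilde f)-C\eta.
\]
Next, $\E\,s'^\pm(X)=\bar s^\pm-\bar a\tilde s^\pm+O(\eta)$. This vector and
$\bar s^\pm$ both have norm at most $\kappa/2$, so that
\[
  \langle\E\,s'^-(X),\E\,s'^+(X)\rangle\leq\langle\bar s^-,\bar s^+\rangle
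  +\bar a\tfrac\kappa2(|\tilde s^-|+|\tilde s^+|)+C\eta.
\]
By~\eqref{eq:pointwise} for $\tilde m$, the gain in the first inequality covers
the loss in the second one.

It remains to bound the penalty $e'$. A value of $p'^-$ is either $0\oplus
\phi(w)$, which contributes nothing by~\eqref{eq:spread}, or $v_0\oplus0$ with
$v_0$ a value of $p^-$. In the latter case, its scalar product with
$\E\,p'^+(X)$ is $\langle v_0,\bar p^+\rangle-\bar a\langle v_0,\tilde
p^+\rangle+O(\eta)$, and $\langle v_0,\tilde p^+\rangle\geq0$. Thus $e'\leq
e+C\eta$, as required.

\medskip

\emph{Step 3: finding a gap.} Assume from now on that~\eqref{eq:spread} fails
for some $w$. We will discard $\tau$ and build a new test of score at least
$c_1$.

Let $G$ be the event that $a^+(X)=1$ and $|V^+(X)-w|\leq\eta^2$. Outside $G$
the integrand in~\eqref{eq:spread} is at most $\exp(-1)$, so
$\P(G)\geq1-2\kappa$. In particular $G$ is nonempty, and
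$\E|w^Z-w^\circ|\geq\dev(w)\geq\eta/2$. The function
$\Psi(z)=\E[1_G|W^+(X+z)-w^z|]$ satisfies $\E\,\Psi(Z)\leq\eta^2$. Hence there
is a value $z\in Q_{2R}$ of $Z$ with
\[
  \Delta\coloneqq|w^z-w^\circ|\geq\frac\eta4+\frac{\Psi(z)}{4\eta}.
\]
On $G$, we have $|W^+(X)-w^\circ|\leq\eta^2\leq\Delta/100$. By Markov's
inequality, $|W^+(X+z)-w^z|\leq\Delta/100$ with probability at least
$1-2\kappa-400\eta\geq9/10$. As $|W^+|\leq2$, this also shows that
$\Delta\leq5$. Lemma~\ref{lem:separate} provides a power of two
$h_0\in[\eta/16,3]$ such that $u_0=\phi_{h_0}(W^+)$ satisfies
\begin{equation}
\label{eq:gap0}
  |\E\,u_0(X)-\E\,u_0(X+z)|\geq1/2.
\end{equation}
The observable $u_0$ is $\delta_0$-local, where $\delta_0=2^{n+3}\delta$.

\medskip

\emph{Step 4: amplifying the gap.} As $\beta>2$, we can fix an integer $A$ such
that $D=2\cdot10^6A^2$ satisfies
\begin{equation}
\label{eq:exponent}
  6D<A^\beta.
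\end{equation}
Let $\delta_i=(6D)^i\delta_0$, and let $P$ be the smallest power of $A$ with
$P\geq2R$. Say that a $\delta_i$-local observable $u_i$, with values in a unit
sphere, has an \emph{$i$-gap} if there are $y,y'\in Q_{2R}$ with
\[
  |y-y'|\leq P/A^i,\qquad|\E\,u_i(X+y)-\E\,u_i(X+y')|\geq1/2.
\]
By~\eqref{eq:gap0}, $u_0$ has a $0$-gap. By~\eqref{eq:shift}, an $i$-gap can
only exist if $A^i\leq CR/\rho$. For such $i$, \eqref{eq:exponent} and
$\delta_0=R^{-\beta+o(1)}$ give
\begin{equation}
\label{eq:local}
  \delta_{i+1}\leq C\delta_0(R/\rho)^{\log(6D)/\log A}\leq\rho^{-\beta}.
\end{equation}

Suppose that $u_i$ has an $i$-gap. Choose, independently of $B$, a vector
$v_i\in Q_r$ with $\theta(v_i)\in[4\delta_i,5\delta_i]$, and consider the
$\delta_{i+1}$-local observable
\[
  W_i(x)=\frac1D\sum_{j=1}^Du_i(x+jv_i).
\]
Subdivide the path from $y$ to $y'$ into $A$ steps of size at most $P/A^{i+1}$,
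within $Q_{2R}$. Across one of them, the mean of $u_i$ changes by at least
$1/(2A)$. Calling its endpoints $y,y'$ again, we get
\[
  |\E\,W_i(X+y)-\E\,W_i(X+y')|\geq1/(3A).
\]

If $W_i(X+y)$ and $W_i(X+y')$ both have variance at most $2/D$, Chebyshev's
inequality shows that Lemma~\ref{lem:separate} applies, with $w,w'$ their
means. We obtain a power of two $h_{i+1}\in[1/(12A),1]$ such that
$u_{i+1}=\phi_{h_{i+1}}(W_i)$ has an $(i+1)$-gap. As $i$ is bounded, this
cannot go on forever.

At some stage, therefore, $W_i(X+y)$ has variance larger than $2/D$ for some
$y\in Q_{2R}$. The diagonal terms contribute at most $1/D$ to this variance.
Hence there are $j<j'$ such that $u_i(X+y+jv_i)$ and $u_i(X+y+j'v_i)$ have
covariance larger than $1/D$. Choose $\hat y$ within distance $r$ of $y+jv_i$,
with $\theta(\hat y)\in[-5\delta_i/2,-3\delta_i/2]$, and set
\begin{equation}
\label{eq:reset}
  s'^-(x)=\tfrac\kappa2u_i(x+\hat y),\qquad
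  s'^+(x)=\tfrac\kappa2u_i(x+\hat y+(j'-j)v_i),\qquad b'=0,\quad p'^\pm=0.
\end{equation}
The observable $s'^-$ is a left one, $s'^+$ is a right one, and both are
$\delta_{i+1}$-local. By~\eqref{eq:local}, this is a test of level $\rho$.
Replacing $y+jv_i$ by $\hat y$ has a negligible effect on the covariance, so
its score is at least $c_1\coloneqq\kappa^2/(8D)$.

\medskip

\emph{Step 5: the list.} Let $\mathcal L(\tau)$ consist of the
tests~\eqref{eq:overwrite} for all allowed $N,t$, and of the
tests~\eqref{eq:reset} for all allowed $N,i,h_0,\dotsc,h_i,y,j,j'$. We have
$i\leq C\log R$, each of $h_1,\dotsc,h_i$ takes a bounded number of values, and
each other parameter takes at most $R^C$ values. So the list has at most $R^C$
elements, and it does not depend on $B$. This proves
Proposition~\ref{prop:step}.\qed

\section{Cutting and regluing}
\label{sec:end}

We now prove Theorem~\ref{thm:random}. It suffices to obtain the bound
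$4\alpha$ with $\epsilon=\alpha$. Let $K$ be large, and $J=\lfloor(\log
K)^2\rfloor$. Below, $o(1)$ denotes a quantity tending to $0$ as $K\to\infty$,
uniformly in $R$, $u$ and $B$.

Let $F_0$ be the finite set of products of at most $J$ swaps with disjoint
supports, each exchanging two disjoint arcs $[\theta(x),\theta(x+y))$ and
$[\theta(x'),\theta(x'+y))$ with $x,x',y\in Q_K$. Let $F$ consist of $F_0$ and
the rotations by $\theta(x)$ for $x\in Q_{K^4}$. Thanks to these rotations, an
$(F,\epsilon)$-invariant $B$ satisfies
\begin{equation}
\label{eq:small_R}
  |\E\av_\rho(u,B)-\E\,u(B)|\leq\epsilon\qquad\text{for }\rho\leq K^4.
\end{equation}
We may therefore assume that $R>K^4$. Put $R_i=R^{(1-\mu)^i}$. Let $k$ be the
first index with $R_k\leq K^4$, let $n$ be the first index with $R_n\leq K$,
and let $\rho=R_n$. Then $R_k\geq K^2$, $\rho\geq\sqrt K$ and $n-k\leq C$.

We start from the test $\tau_0=(c_1u,0,0,0,0)$, of level $R$ and score
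$c_1\av_R(u,B)\leq c_1$. Always taking the best test in the list would be too
sensitive to changes in $B$, so we choose at random. For $i<k$, given $B$ and
$\tau_i$, let $\tau_{i+1}$ be the element $\tau\in\mathcal L(\tau_i)$ with
probability proportional to
\[
  \exp\bigl((\log R_i)^2\,S_{R_{i+1}}(\tau,B)\bigr).
\]
Let $\nu_B$ be the law of $\tau_k$. For the last steps we keep all
possibilities: let $\mathcal D(\tau_k)$ be the set of tests of level $\rho$
obtained from $\tau_k$ by applying $\mathcal L$ a further $n-k$ times. It has
at most $K^C$ elements.

\begin{lem}
\label{lem:good} If $\av_\rho(u,B)\leq\av_R(u,B)-\alpha$, then with
$\nu_B$-probability $1-o(1)$ there is $\tau\in\mathcal D(\tau_k)$ with
$\Cov_\rho(\tau,B)\geq c_1\alpha-o(1)$.
\end{lem}
\begin{proof}
The score of $\tau_{i+1}$ is within $(\log R_i)^{-1/12}$ of the best one in the
list, except with probability at most $R_i^C\exp(-(\log
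R_i)^{2-1/12})\leq1/R_i$. The sums of $1/R_i$ and of $(\log R_i)^{-1/12}$ over
$i<n$ are $o(1)$. By Proposition~\ref{prop:step}, with probability $1-o(1)$
some $\tau\in\mathcal D(\tau_k)$ has score at least $c_1\av_R(u,B)-o(1)$. Its
first component is at most $c_1u$, and we conclude
with~\eqref{eq:score_cov}.
\end{proof}

\begin{lem}
\label{lem:stable} For $g\in F_0$, the total variation distance between $\nu_B$
and $\nu_{gB}$ is $o(1)$.
\end{lem}
\begin{proof}
Let $\tau$ be a test of level $r\geq K^2$, and $m$ the associated observable.
If $\theta(x)$ is at distance more than $r^{-\beta}$ from the at most $4J$
discontinuities of $g$, then $m_{gB}(gx)=m_B(x)$. By Lemma~\ref{lem:dense},
this holds for $x=X_r$ except with probability $CJr^{-1/2}$. Moreover, $g$ is a
bijection of $\Z^d$ moving points by at most $2K$, so the laws of $gX_r$ and
$X_r$ are within $CK/r\leq Cr^{-1/2}$. Therefore
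\[
  |S_r(\tau,gB)-S_r(\tau,B)|\leq CJr^{-1/2}.
\]
Given $\tau_i$, the laws of $\tau_{i+1}$ for $B$ and for $gB$ are thus within
$CJ(\log R_i)^2R_{i+1}^{-1/2}$. The sum of these bounds over $i<k$ is at most
$CJ(\log K)^2/K$.
\end{proof}

Let $\delta=\rho^{-\beta}$, and choose $y\in Q_K$ with
$\theta(y)\in[2\delta,3\delta]$. Independently of everything else, draw a
sample of independent uniform points $x_1,x_1',\dotsc,x_J,x_J'$ in $Q_\rho$.
Call it \emph{separated} if their images under $\theta$ are at mutual distance
at least $5\delta$. By Lemma~\ref{lem:dense}, this has probability $1-o(1)$.
For a test $\tau$ of level $\rho$, set
\[
  \Phi_j(\tau,B)=\tfrac12\bigl\langle\xi^-_B(x_j)-\xi^-_B(x_j'),\;
  \xi^+_B(x_j)-\xi^+_B(x_j')\bigr\rangle.
\]
For fixed $\tau$ and $B$, these are independent variables in $[-2,2]$, with
mean $\Cov_\rho(\tau,B)$. Let $c=c_1\alpha/2$, and let $\mathcal E(\tau_k,B)$
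be the event that the sample is separated and that
\[
  \frac1J\sum_{j=1}^J\Phi_j(\tau,B)\geq c
  \qquad\text{for some }\tau\in\mathcal D(\tau_k).
\]
If $B$ satisfies the assumption of Lemma~\ref{lem:good}, then this lemma and
Chebyshev's inequality show that $\mathcal E(\tau_k,B)$ has probability
$1-o(1)$.

On the other hand, almost invariance makes this event unlikely. Fix a separated
sample. For $\sigma\in\{\pm1\}^J$, let $g_\sigma\in F_0$ exchange the arcs
$[\theta(x_j),\theta(x_j+y))$ and $[\theta(x'_j),\theta(x'_j+y))$ for each $j$
with $\sigma_j=-1$. It fixes the $\delta$-neighborhoods to the left of all
sample points, and exchanges those to the right of $x_j$ and $x_j'$ when
$\sigma_j=-1$. Hence
\[
  \Phi_j(\tau,g_\sigma B)=\sigma_j\Phi_j(\tau,B).
\]
By Hoeffding's inequality and a union bound over $\mathcal D(\tau_k)$, for any
$\tau_k$ and $B$, the proportion of $\sigma$ for which $\mathcal
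E(\tau_k,g_\sigma B)$ holds is at most $K^Ce^{-c^2J/8}=o(1)$.

Let now $B$ be random and $(F,\epsilon)$-invariant. For every $\sigma$, almost
invariance and then Lemma~\ref{lem:stable} give
\begin{align*}
  \E\,\nu_B\{\tau_k:\mathcal E(\tau_k,B)\}
  &\leq\E\,\nu_{g_\sigma B}\{\tau_k:\mathcal E(\tau_k,g_\sigma B)\}+\epsilon\\
  &\leq\E\,\nu_B\{\tau_k:\mathcal E(\tau_k,g_\sigma B)\}+\epsilon+o(1).
\end{align*}
Averaging over $\sigma$, and then over the sample, we find that $\mathcal
E(\tau_k,B)$ has probability at most $\epsilon+o(1)$. Comparing the two
estimates,
\[
  \P\bigl(\av_\rho(u,B)\leq\av_R(u,B)-\alpha\bigr)\leq\epsilon+o(1).
\]
With~\eqref{eq:small_R}, this yields
$\E\av_R(u,B)\leq\E\,u(B)+\alpha+2\epsilon+o(1)$, and the same holds for $1-u$.
Taking $\epsilon=\alpha$ and $K$ large proves Theorem~\ref{thm:random}, and
with it Theorem~\ref{main_thm}.\qed

\begin{thebibliography}{JMMS18}

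\bibitem[Bur91]{burger} M.~Burger, \emph{Kazhdan constants for
$\mathrm{SL}(3,\Z)$}, J. Reine Angew. Math. \textbf{413} (1991), 36--67.

\bibitem[Cor06]{cornulier_relative} Y.~Cornulier, \emph{Relative Kazhdan
property}, Ann. Sci. \'Ecole Norm. Sup. \textbf{39} (2006), 301--333.

\bibitem[Cor14]{cornulier_bourbaki} Y.~Cornulier, \emph{Groupes
pleins-topologiques}, S\'eminaire Bourbaki, exp.~1064, Ast\'erisque
\textbf{361} (2014).

\bibitem[DFG13]{DFG} F.~Dahmani, K.~Fujiwara and V.~Guirardel, \emph{Free
groups of interval exchange transformations are rare}, Groups Geom. Dyn.
\textbf{7} (2013), 883--910.

\bibitem[DFH$^+$15]{dwork} C.~Dwork, V.~Feldman, M.~Hardt, T.~Pitassi,
O.~Reingold and A.~Roth, \emph{Preserving statistical validity in adaptive data
analysis}, Proc. STOC 2015.

\bibitem[Gar18]{garban} C.~Garban, \emph{Inverted orbits of exclusion
processes, diffuse-extensive-amenability and (non-?)amenability of the interval
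exchanges}, arXiv:1804.01981.

\bibitem[Gou26]{gouezel} S.~Gou\"ezel, \emph{Almost every pair of interval
exchange transformations does not generate a free group}, arXiv:2610.29993.

\bibitem[Jar31]{jarnik} V.~Jarn\'ik, \emph{\"Uber die simultanen diophantischen
Approximationen}, Math. Z. \textbf{33} (1931), 505--543.

\bibitem[JM13]{JM} K.~Juschenko and N.~Monod, \emph{Cantor systems, piecewise
translations and simple amenable groups}, Ann. of Math. \textbf{178} (2013),
775--787.

\bibitem[JMMS18]{JMMS} K.~Juschenko, N.~Matte Bon, N.~Monod and M.~de la Salle,
\emph{Extensive amenability and an application to interval exchanges}, Ergodic
Theory Dynam. Systems \textbf{38} (2018), 195--219.

\bibitem[MT07]{MT} F.~McSherry and K.~Talwar, \emph{Mechanism design via
differential privacy}, Proc. FOCS 2007.

\bibitem[Sch70]{schmidt} W.~M. Schmidt, \emph{Simultaneous approximation to
algebraic numbers by rationals}, Acta Math. \textbf{125} (1970), 189--201.

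\bibitem[Sha99]{shalom} Y.~Shalom, \emph{Bounded generation and Kazhdan's
property (T)}, Publ. Math. IH\'ES \textbf{90} (1999), 145--168.

\bibitem[Tao08]{tao} T.~Tao, \emph{Norm convergence of multiple ergodic
averages for commuting transformations}, Ergodic Theory Dynam. Systems
\textbf{28} (2008), 657--688.

\end{thebibliography}
\end{document}
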